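\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\eps}{\varepsilon}

\title{Noise forces round robin:\\ tight bounds for interactive coding with a fixed order of speaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cost of running a protocol over a noisy channel when the order of speaking is fixed in advance, both in the protocol and in its simulation. Coding schemes usually begin by making the $p$ parties speak in turns, which loses a factor of~$p$.

We prove that this loss is unavoidable at every positive noise level. Over a noisy channel of Shannon capacity~$C$, some binary protocols of length~$N$ require $(p-o(1))N/C$ transmissions, even with noiseless feedback. With feedback, this many suffice over every binary-input channel. For two parties this settles the binary case of a conjecture of Haeupler (2014), with the optimal constant. Against a deterministic scheme, a constant number of erasures already forces the factor~$p$.

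The same method shows that general computation in the binary noisy broadcast model has overhead $\Omega(\sqrt{\log N/\log\log N})$. This nearly matches the upper bound of Efremenko, Kol, Paramonov and Saxena (2021), whose lower bound needed an alphabet of polynomial size.
\end{abstract}

\section{Introduction}

Suppose that several parties wish to run a protocol, and that the channel between them is noisy. Schulman~\cite{Sch92,Sch96} showed that two parties can do so while increasing the communication by only a constant factor. Finding the best factor has been a central goal of \emph{interactive coding} ever since.

Most work on this question assumes that the protocol is alternating. The schemes of Gelles and Iyer~\cite{GI} are typical. They simulate an alternating protocol of length~$N$ with $2N+4T$ bits when an unknown number~$T$ of transmissions is erased. A general protocol is first made alternating by inserting dummy bits, which may double its length. With $p$ parties, the analogous step imposes a round-robin order and costs a factor of~$p$.

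For two parties and weak noise, this preliminary step accounts for almost the entire overhead, since alternating protocols can be coded at rate $1-O(\sqrt\eps)$ when bits are flipped with probability~$\eps$~\cite{Hae14}. It also looks wasteful. If the order of speaking is known in advance, one might hope to follow it and leave a little slack for corrections.

Haeupler~\cite{Hae14} conjectured that this hope fails: if the order is sufficiently irregular, schemes with a fixed order cannot reach a rate that tends to~$1$ as the noise vanishes. Efremenko, Kol, Paramonov and Saxena~\cite{EKPS23} showed that such protocols exist over large alphabets, bounding the rate by some constant below~$1$. Their result does not cover the binary alphabet. There, the bound of Kol and Raz~\cite{KR13} is $1-\Omega(\sqrt{H(\eps)})$, which tends to~$1$.

Our main result settles the binary case. It gives the exact factor, for any number of parties and at any noise level. Call a channel \emph{noisy} if some output symbol is possible under every input. Erasure and symmetric channels are noisy, and so is every binary-input channel of capacity less than~$1$.

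\begin{theorem}[main, informal]\label{thm:main}
Let $p\ge2$ and let $W$ be a noisy channel of Shannon capacity $C>0$. There are binary $p$-party protocols of length~$N$, with a fixed order of speaking, for which every fixed-order coding scheme needs
\[
(p-o(1))\,N/C
\]
uses of~$W$. This holds even if the parties share randomness and all of them see every channel output. If $W$ has binary input, then with these resources $(p+o(1))N/C$ uses suffice for every protocol.
\end{theorem}

Thus the best rate is exactly $C/p$ over every noisy binary-input channel with feedback, although it is~$1$ over a noiseless one. The lower bound also applies without feedback. For two parties and the ordinary binary symmetric channel, it places the best rate for general protocols between $\frac12-O(\sqrt\eps)$ and $\frac12(1-H(\eps))$. The limit as $\eps\to0$ is therefore~$\frac12$.

Very little noise is needed if it is placed adversarially.

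\begin{theorem}[erasures, informal]\label{thm:main2}
For every $p\ge 2$ and $\eta>0$ there is a constant~$T_0$ such that some binary $p$-party protocols of length~$N$ require $(1-\eta)pN$ bits in every deterministic fixed-order scheme that withstands $T_0$ erasures.
\end{theorem}

In the setting of~\cite{GI}, this rules out a bound of the form $(2-\eta)N+f(T)$ for general protocols, whatever the function~$f$. For fixed~$T$ the constant~$2$ is attained, by making the protocol alternating and applying the deterministic scheme of~\cite{CS20}.

Our last result concerns the noisy broadcast model~\cite{Gal88}, in which each party receives its own independently corrupted copy of every transmission. Efremenko, Kol, Paramonov and Saxena~\cite{EKPS21} gave a scheme with overhead $\tilde O(\sqrt{\log N})$, and proved a lower bound of $\Omega(\sqrt{\log N})$ for alphabets of polynomial size. For the original binary model, the best lower bound we know of is $\Omega(\log\log N)$, due to Goyal, Kindler and Saks~\cite{GKS08}.

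\begin{theorem}[noisy broadcast, informal]\label{thm:main3}
Some binary protocols of length~$N$ require $\Omega\big(N\sqrt{\log N/\log\log N}\big)$ transmissions in the binary noisy broadcast model, even if the noise consists only of erasures.
\end{theorem}

Together with~\cite{EKPS21}, this determines the overhead of the binary model to be $\tilde\Theta(\sqrt{\log N})$.

\subparagraph{Organization.}
The rest of this section outlines the proofs and reviews earlier work. Section~\ref{sec:model} defines the models. Section~\ref{sec:general} proves a general lower bound for pointer chasing. Section~\ref{sec:rr} derives from it the lower bounds of Theorems~\ref{thm:main} and~\ref{thm:main2}, and Section~\ref{sec:scheme} gives the matching scheme. Theorem~\ref{thm:main3} is proved in Section~\ref{sec:bc}.

\subsection{Proof Overview}

The hard protocol chases pointers down a tree. Its levels are grouped into \emph{blocks}, and each block has one of many \emph{types}, which determines who speaks and for how long. We cut the simulation into \emph{windows}, each slightly too short to complete a block by round robin. A window can still complete a block if its order of speaking suits the block's type. We choose the types so that any one window suits at most $K$ of them. To beat round robin, the parties must often be at a block that the current window suits.

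The scheme knows the sequence of types, so it can plan a route of such coincidences, along with fallback routes to be used after errors. We show that only a bounded number of these routes can be disjoint. Otherwise two routes would often be at different blocks of the same type at the same time, and a random sequence of types does not allow that. By the max-flow min-cut theorem, a bounded set of coincidences meets \emph{all} routes. Noise wipes out such a set with constant probability, and we find linearly many such sets in disjoint windows.

Over a binary alphabet, the parties need not be at a definite place in the tree. They may send parts of messages, guess messages, or send information about distant levels for later use. Our messages are short, so lucky guesses occur at a positive rate, possibly far more often than the bursts of noise that we rely on. We handle this with a referee who, after each window, reveals enough to make the remaining tree almost uniform again. The extra progress he concedes is dominated by a sequence of independent random variables that is also independent of the noise. We can therefore fix this sequence first and choose the cuts afterwards.

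In the matching scheme the parties repeatedly form a public guess of the transcript. Each sends one bit, with the capacity-achieving distribution, about its first disagreement with the guess. One of these $p$ bits is determined by the true transcript, so $p$ transmissions convey at least $C$ bits about it.

\subsection{Related Work}

Rates approaching~$1$ for alternating protocols were obtained in~\cite{KR13,Hae14,CS20}, and for erasure and feedback channels in~\cite{GH17}. Unknown amounts of noise were studied in~\cite{DHMSY18,GI,FGG24}. Gelles~\cite{Gel17} surveys the field.

Two neighboring models should be distinguished from ours. First, the order of the \emph{noiseless} protocol may depend on the inputs. Then a factor of~$2$ is lost for a simple reason, even without noise: the first bit may decide who sends all the others. Ben-Yishai, Kim, Ordentlich and Shayevitz~\cite{BKOS} derive the bound $C/2$ in this way, and note that for predetermined orders the corresponding bound is only~$C$. Second, the order of the \emph{scheme} may depend on the noise. Without feedback this requires a channel that specifies what happens when several parties, or none, speak. In that model the loss can be avoided~\cite{Hae14,HV17,EKS18}, and our lower bounds do not apply.

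The closest results to ours are~\cite{EKPS23,EKPS21}, discussed above. We follow~\cite{EKPS23} in studying pointer chasing through subsequences of the order of speaking. For many parties, the bounds of~\cite{GKS08,BEGH18,EKPS21}, in their respective models, are at most logarithmic in the number of parties. The bound of Theorem~\ref{thm:main} is linear, for sufficiently long protocols.

Several ingredients come from earlier work. The lower bounds of~\cite{KR13,BEGH18} use the fact that an unpredictable pointer dilutes information about subtrees. Revealing information to restore near-uniformity is familiar from lifting theorems~\cite{GPW17}. Our block types in Section~\ref{sec:rr} are the strings of Bukh and Ma~\cite{BM14}. Guruswami, Haeupler and Shahrasbi~\cite{GHS20} proved that these are list decodable from insertions and deletions; we include a short proof of the case we need. Our sequence of types has the self-matching property of Haeupler and Shahrasbi~\cite{HS17}. Our scheme combines posterior matching~\cite{Hor63,SF11} with the search for a first disagreement used in protocol compression~\cite{BBCR13}.

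\section{Model Definition}\label{sec:model}

\subparagraph*{Standard notations.}
We write $[n]=\{1,\dots,n\}$, and $\log$ is the binary logarithm. The letter $U$ stands for the uniform distribution on the set at hand. Relative entropy and total variation distance are denoted by $\KL$ and $\TV$. Pinsker's inequality gives $\TV\le\sqrt{\min\{\KL,1\}}$. The string $a^r$ consists of $r$ copies of~$a$.

\subparagraph*{Interactive computation.}
Each party holds a private input. In every timestep of a \emph{protocol}, one party announces a bit that depends on its input and on the earlier bits. The identity of the speaker depends only on the timestep. The \emph{transcript} is the sequence of announced bits.

\subparagraph*{Noise.}
A \emph{channel} $W$ is memoryless, with finite alphabets and Shannon capacity $C>0$. We assume that every symbol of its output alphabet~$\mathcal Y$ can occur. Let $Q$ be the output distribution under a capacity-achieving input distribution. Then $Q$ is positive on~$\mathcal Y$, and
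\begin{equation}\label{eq:kkt}
\KL(W(\cdot|x)\,\|\,Q)\le C\quad\text{for every input }x,
\end{equation}
with equality for every input of positive probability~\cite[Section 4.5]{Gal68}.

In the \emph{blackboard model} over~$W$, the speaker feeds a symbol into~$W$ and all parties, including the speaker, see the output. For two parties this is the channel $W$ with noiseless feedback. In the \emph{noisy broadcast model}, the speaker sends a bit, and each other party receives a copy that is flipped with probability $\eps\in(0,\frac12)$, independently. In its erasure version, each copy is instead erased with probability $\eps\in(0,1)$.

\subparagraph*{Coding schemes and order of speaking.}
A \emph{coding scheme} for a protocol $\pi$ runs in one of these models and aims to let the parties output the transcript of~$\pi$. Its \emph{schedule} is the sequence of its speakers, and its \emph{length} is the length of the schedule. The schedule may depend on~$\pi$ and on shared randomness, but not on the inputs or the noise.

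Our lower bounds for random noise hold on average over uniformly random inputs, and the hard protocol does not depend on the scheme. We may therefore fix all the coins and treat the scheme as deterministic. Short protocols and schemes can be padded to any greater length.

\section{A lower bound for pointer chasing}\label{sec:general}

Throughout this section we fix a channel~$W$, which may be noiseless, a number $\delta\in(0,\frac14]$, and positive integers $K,b,w,R$. The scheme will consist of $R$ windows of at most $w$ timesteps each. Put
\[
k=\lceil 3K/\delta\rceil,\qquad m=8k^6(K+1),\qquad n=\lceil(1+4\delta)R\rceil\le 2R .
\]
Constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $W$ and~$\delta$.

\subsection{The Protocol}

A \emph{level} has an \emph{owner} $o$, which is one of $p$ parties, an integer \emph{quota} $r\ge b$, and an integer \emph{length} $\ell\ge(1+\delta)Cr$. A sequence of levels defines a tree. A node at depth $i-1$ has one child for every string in $\{0,1\}^{\ell_i}$. It also carries a \emph{label} from that set, which is part of the input of~$o_i$. Following the labels from the root gives \emph{the path}. In the pointer chasing protocol, the owners announce the labels on the path one after another. The quotas are used only in the analysis. A scheme may involve any number of further parties who hold no input.

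A \emph{block} is a sequence of at least two levels. If it has $h$ levels, its \emph{word} is the string
\[
o_1^{r_1}o_2^{r_2}\cdots o_{h-1}^{r_{h-1}},
\]
which omits the last level. Suppose that we are given $m$ blocks, indexed by \emph{types} in~$[m]$, such that in any concatenation of them consecutive levels have different owners. Let $Z$ be the largest of $p$, $w$, $K+1$ and the number of levels in any block. We assume that
\begin{equation}\label{eq:b}
b\ge c_0\log Z
\end{equation}
for a sufficiently large constant $c_0=c_0(W,\delta)$. In particular, all lengths are at least~$4$.

A \emph{self-matching} of size $u$ in a string $\sigma$ consists of positions $z_1<\dots<z_u$ and $z'_1<\dots<z'_u$ such that $z_i\ne z'_i$ and $\sigma_{z_i}=\sigma_{z'_i}$ for all~$i$.

\begin{lemma}\label{lem:string}
There is a string $\sigma\in[m]^n$ in which equal entries are more than $K$ positions apart and every self-matching has size less than $n/k^3$.
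\end{lemma}
\begin{proof}
Let $\sigma_z$ be the pair formed by $z\bmod(K+1)$ and an independent uniform element of $[8k^6]$. The first property is immediate. Put $u=\lceil n/k^3\rceil$ and fix two sequences of positions as in the definition. The map $z_i\mapsto z'_i$ is increasing and has no fixed point, so it has no cycle. The $u$ pairs thus form a forest, and all $u$ equalities hold with probability at most $(8k^6)^{-u}$. There are at most $\binom nu^2\le(ek^3)^{2u}$ choices of positions, and $e^2<8$.
\end{proof}

Our protocol $\pi_\sigma$ is pointer chasing on the concatenation of the blocks of types $\sigma_1,\dots,\sigma_n$. All labels are independent and uniform.

\subsection{Analysis of a Single Window}

\subparagraph*{Preliminaries.}
A \emph{window} consists of at most $w$ timesteps with a fixed schedule. In each timestep the speaker sends a function of its input and of all earlier channel outputs. The transmissions pass through~$W$, except that the first one in the window may pass through an arbitrary channel with the same alphabets.

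We follow the execution with the help of a referee, whose notes the parties do not see. He writes down every channel output. At times of his choosing he also \emph{reveals} the next label on the path, or runs the test described below. His notes form the \emph{history}. The revealed labels lead to the \emph{current node}, which is the root of the \emph{current subtree}.

Given the inputs and the earlier notes, the probability of each new note depends on the input of a single party. Hence the inputs of the parties are independent given any history. Let $\mu_P$ be the conditional law of the labels of party $P$ in the current subtree, and put
\[
d_P=\KL(\mu_P\|U),\qquad \Delta=\sum_P d_P .
\]
A history is \emph{clean} if $\mu_P\le 2U$ pointwise for every~$P$. The empty history is clean, and so is any history that has reached a leaf. Instructions to reveal labels beyond a leaf are ignored.

In a \emph{test}, the referee writes down one flag for each of the $p$ parties. If $P$'s labels in the current subtree are~$s$, its flag is~$1$ with probability $\min\{1,U(s)/\mu_P(s)\}$. The test \emph{passes} if all the flags are~$1$ and $\TV(\mu_P,U)\le\frac12$ for all~$P$. A flag is $0$ with probability $\TV(\mu_P,U)$. Given that it is~$1$, the law $\mu_P$ becomes $\min\{\mu_P,U\}/(1-\TV(\mu_P,U))$. So a test that passes leaves a clean history, and
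\begin{equation}\label{eq:test}
\Pr[\text{the test fails}]\le 2\sum_P\sqrt{\min\{d_P,1\}} .
\end{equation}

\subparagraph*{Technical lemmas.}
We begin with the effect of revealing one label.

\begin{lemma}\label{lem:reveal}
Fix a history. Let $O$ own the current node and let $\nu$ be the conditional law of its label. For $j$ in the support of~$\nu$, let $d_P^j$ be the value of $d_P$ after the label is revealed to be~$j$. Then
\[
\sum_j d_P^j\le d_P\quad\text{for }P\ne O,\qquad\qquad \sum_j\nu(j)\,d_O^j\le d_O-\KL(\nu\|U).
\]
\end{lemma}
\begin{proof}
For $P\neq O$, the label is independent of $P$'s input. So $d_P^j$ is the relative entropy of the marginal of $\mu_P$ on the subtree of child~$j$. These subtrees are disjoint, and the first inequality follows from subadditivity of entropy. The second follows from the chain rule and from the fact that taking marginals does not increase relative entropy.
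\end{proof}

\begin{lemma}\label{lem:recover}
Fix a history and an integer $u\ge32p^2\Delta$. If the referee reveals at least $2u$ labels and then runs a test, it passes with probability at least~$\frac12$.
\end{lemma}
\begin{proof}
We may assume that $\Delta>0$ and that no leaf is reached. By Lemma~\ref{lem:reveal}, each $d_P$ is a supermartingale as labels are revealed. By concavity, $\E\min\{d_P,1\}$ does not increase. Let $\varphi_P$ be its final value.

Consider one label, with owner $O\ne P$, law $\nu$ and length~$\ell$. If $\max_j\nu(j)\le\frac12$, then $d_P$ drops in expectation by at least $d_P/2$. Otherwise $\KL(\nu\|U)\ge \ell/2-1\ge1$, and $d_O$ drops in expectation by at least~$1$. In both cases the total drops in expectation by at least $\frac12\min\{d_P,1\}$.

At least $u$ of the labels are not owned by~$P$. Hence $u\varphi_P/2\le\Delta$, so $\varphi_P\le1/(16p^2)$. Now apply \eqref{eq:test} and Jensen's inequality.
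\end{proof}

\begin{lemma}\label{lem:deficiency}
Suppose that, after a clean history, the referee reveals a fixed number of labels and writes other notes that together take at most $G$ values. Then at the end $\E\Delta\le p+\log G$, and $\Pr[\Delta>p+\log G+x]\le2^{-x}$ for all $x\geq 0$.
\end{lemma}
\begin{proof}
Condition on the clean history. Let $v$ be the revealed labels, $g$ the other notes, and $s$ the labels in the new current subtree. Then $\Pr[v,g,s]\le\Pr[v,s]\le2^p\,U(v)U(s)$. Therefore $\Delta\le p+\log(U(v)/\Pr[v,g])$. The expectation of $U(v)/\Pr[v,g]$ is at most $\sum_{v,g}U(v)\le G$. The claims follow from Jensen's and Markov's inequalities.
\end{proof}

The next lemma is the main one of this part. It says that a window almost never gets past a block whose word it does not contain.

\begin{lemma}\label{lem:window}
There is a random nonnegative integer $\xi$ with $\E\xi^2\le\delta/2$, whose law depends only on the parameters, such that the following holds. Suppose that a window starts from a clean history at the end of block~$z$. Let $1\le j\le K+1$, and suppose that the word of block $z+j$ is not a subsequence of the window's schedule. Then the referee can record the whole window and reach a clean history at the end of block $z+j+X$, where $X\ge0$ is stochastically dominated by~$\xi$.
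\end{lemma}
\begin{proof}
The referee goes through the levels of blocks $z+1,\dots,z+j$, of which there are at most~$Z^2$. At a level with quota~$r$, he lets the window run until the owner has spoken $r$ more times or the window is over, and then reveals the label. These times depend only on the schedule. By the assumption on the word, the window is over when the second-to-last label is revealed. After the last label he runs a test, which we call test~$0$.

Put $\gamma=\delta Cb/4$ and $\Gamma=p+w\log|\mathcal Y|=O(Z)$. Call the history just after a label is revealed \emph{good} if $d_P\le2^{-\gamma/2}$ for every party $P$ other than that label's owner. Call the initial history good as well.

\emph{Step 1: the next label stays unpredictable.}
Fix a good history. Let the next level have owner $O$, quota $r$ and length~$\ell$, and let $\nu$ be the law of its label. Call a value \emph{heavy} if its $\nu$-probability exceeds $2^{1-\ell}$. For the initial history there are no heavy values. For any other good history $d_O\le 2^{-\gamma/2}$, because consecutive owners differ. So the label is heavy with probability at most $2\TV(\nu,U)\le2^{1-\gamma/4}$.

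Let $y$ be the channel outputs from now until the label is revealed. Let $F(y)$ be the set of values whose probability given $y$ exceeds $2^{-\gamma}$, so that $|F(y)|\le2^\gamma$. Consider a second experiment in which the outputs of $O$'s transmissions are drawn from~$Q$. In it $y$ is independent of $O$'s input, so the label is a non-heavy member of $F(y)$ with probability at most $2^{\gamma+1-\ell}$.

The log-likelihood ratio of the real experiment to the second one is a sum of at most $r$ terms, one for each transmission of~$O$. The term of the first transmission of the window, if present, is at most $O(1)$. The other terms are bounded by $O(1)$ in absolute value, and by~\eqref{eq:kkt} their conditional means are at most~$C$. By Azuma's inequality, the sum exceeds $(1+\delta/4)Cr$ with probability $2^{-\Omega(r)}$. So in the real experiment the label lies in $F(y)$ with probability at most
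\[
2^{1-\gamma/4}+2^{-\Omega(r)}+2^{(1+\delta/4)Cr+\gamma+1-\ell}\le 2^{-\Omega(b)} .
\]

\emph{Step 2: an unpredictable label leads to a good history.}
Consider the moment just before the label is revealed. By Lemma~\ref{lem:deficiency}, $\E\Delta\le\Gamma$ at this moment, where we condition only on the initial history. By Lemma~\ref{lem:reveal}, the values outside $F(y)$ contribute at most $2^{-\gamma}\Gamma$ to the expectation of $\sum_{P\ne O}d_P$ after the reveal. By Markov's inequality, the probability that the label is outside $F(y)$ and the new history is not good is at most $2^{-\gamma/2}\Gamma$.

A union bound over the levels shows that all the histories are good, except with probability $O(Z^3)2^{-\Omega(b)}$. No transmission occurs between the last two reveals. Hence, if the second-to-last history is good, Lemma~\ref{lem:reveal} shows that the last owner $O$ also has $\E d_O\le2^{-\gamma/2}$ at the end. By~\eqref{eq:test}, test~$0$ fails with probability at most some $\lambda=O(Z^3)2^{-\Omega(b)}$, and $\lambda\le1$ by~\eqref{eq:b}.

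\emph{Step 3: recovery.}
For $a=1,2,\dots$, until some test has passed, the referee reveals the labels of $2u_a$ more blocks and runs test~$a$, where
\[
u_a=\lceil32p^2(\Gamma+pa+a)\rceil=O(Z^3a).
\]
For the analysis, imagine that he continues even after a test has passed. By Lemma~\ref{lem:deficiency}, just after test $a-1$ we have $\Delta\le\Gamma+pa+a$ except with probability~$2^{-a}$. Let $f_a$ be the probability that tests $0,\dots,a$ all fail. Lemma~\ref{lem:recover} gives $f_a\le f_{a-1}/2+2^{-a}$. Therefore
\[
f_a\le\min\{\lambda,\ (a+1)2^{-a}\}.
\]
Let $A$ be a random nonnegative integer with $\Pr[A>a]$ equal to the right-hand side, and put $\xi=\sum_{a=1}^A2u_a$. Then $\xi$ dominates the number of extra blocks. Since $\Pr[A>a]\le\sqrt{\lambda(a+1)2^{-a}}$, we have $\E A^4=O(\sqrt\lambda)$. So $\E\xi^2=O(Z^6\sqrt\lambda)$, which is at most $\delta/2$ by~\eqref{eq:b}.
\end{proof}

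\subsection{Analysis of the Whole Execution}

Consider a sequence of $R$ windows. A \emph{cell} is a pair $(t,z)\in[R]\times[n]$; it belongs to window~$t$ and has type~$\sigma_z$. It is \emph{open} if the word of block $z$ is a subsequence of the schedule of window~$t$, and \emph{closed} otherwise. Suppose that we have \emph{lists} $L_1,\dots,L_R\subseteq[m]$, each of size at most~$K$, such that every open cell $(t,z)$ satisfies $\sigma_z\in L_t$.

The lists and any nonnegative integers $\xi_1,\dots,\xi_R$ define a network. Its vertices are $v_{t,z}$ for $1\le t\le R+1$ and $0\le z\le n$. For each $t\le R$ it has two kinds of edges:
\begin{itemize}
\item an edge $v_{t,z-1}\to v_{t,z}$ whenever $\sigma_z\in L_t$, which we identify with the cell $(t,z)$;
\item a \emph{free} edge $v_{t,z}\to v_{t+1,z'}$ whenever $z\le z'\le z+1+\xi_t$.
\end{itemize}
A \emph{route} is a directed path from $v_{1,0}$ to some $v_{R+1,z}$. It is \emph{winning} if $z\ge(1+3\delta)R$. The cells that a route uses in one window are consecutive. By Lemma~\ref{lem:string}, there are at most $K$ of them and their types are distinct.

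\begin{lemma}\label{lem:route}
An execution of the $R$ windows can be coupled with independent copies $\xi_1,\dots,\xi_R$ of~$\xi$ so that the final history determines a route that uses no closed cell. Given a final history whose route is not winning, each party outputs the transcript with probability at most $2^{p-\delta R}$.
\end{lemma}
\begin{proof}
Put $z_0=0$. Suppose that window $t$ starts from a clean history at the end of block~$z_{t-1}$. Let $y_t\le n$ be maximal such that all cells $(t,z)$ with $z_{t-1}<z\le y_t$ are open. Then $y_t\le z_{t-1}+K$. If $y_t=n$, the referee records the window and reveals the whole path, and we put $z_t=n$ and $X_t=0$. Otherwise Lemma~\ref{lem:window} gives a clean history at the end of block $z_t=y_t+1+X_t$.

Given the past, $X_t$ is dominated by~$\xi$. Quantile coupling, one window at a time, gives $\xi_t\ge X_t$ that has the law of $\xi$ and is independent of the past. The positions $y_t$ and $z_t$ describe the required route.

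If the route is not winning, the final history is clean and more than $\delta R$ blocks remain. Fix a party $P$ and its input. This fixes its output. The other parties' labels in the current subtree still have joint law at most $2^pU$. Every remaining block has a level that $P$ does not own. So the output is correct only if at least $\delta R$ specified bits of these labels take specified values.
\end{proof}

A \emph{barrier} is a set of cells that meets every winning route.

\begin{lemma}\label{lem:barrier}
If $\sum_t\xi_t\le\delta R$, then there are $\lfloor\delta R/(Kk)\rfloor$ barriers, each with fewer than $k$ cells, such that no window contains cells of two of them.
\end{lemma}
\begin{proof}
We find the barriers one at a time. Let $S$ be the set of windows met by those found so far, so that $|S|\le\delta R/K$. Give capacity~$1$ to the cells in windows outside~$S$, and call them unit cells. Give infinite capacity to all other edges. By the max-flow min-cut theorem and integrality of flows, either fewer than $k$ unit cells form a barrier, or there are $k$ winning routes no two of which share a unit cell. We rule out the second case.

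The free edges of a route advance it by at most $(1+\delta)R$ blocks. So a winning route uses at least $2\delta R$ cells. At most $K|S|\le\delta R$ of them lie in windows of~$S$. Together, the $k$ routes thus use at least $k\delta R\ge3KR$ unit cells.

Call a window outside $S$ \emph{crowded} if two of the cells used in it have the same type. These cells belong to different routes and have different positions. Fix two routes, and choose one such pair of cells from every window in which these two routes have one. The chosen positions form a self-matching of~$\sigma$, so there are fewer than $n/k^3$ such windows. The number of crowded windows is therefore at most $\binom k2n/k^3\le R/k$.

A crowded window contains at most $kK$ used cells. Any other window outside $S$ contains at most~$K$, one for each type in its list. Hence at most $2KR$ unit cells are used, a contradiction.
\end{proof}

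We now add the noise. Its role is to close cells at random.

\begin{theorem}\label{thm:general}
Consider a scheme for $\pi_\sigma$. Let $\omega_1,\dots,\omega_R$ be random variables that are independent of each other and of the inputs, and suppose the following.
\begin{enumerate}
\item Given $\omega=(\omega_1,\dots,\omega_R)$, the execution is a sequence of $R$ windows, and the schedule of window $t$ depends only on~$\omega_t$.
\item The same lists $L_1,\dots,L_R$, of size at most $K$, are valid for every~$\omega$.
\item Any set of at most $k$ cells is entirely closed with probability at least~$q$.
\end{enumerate}
Then each party outputs the transcript with probability at most
\[
(1-q)^{\lfloor\delta R/(Kk)\rfloor}+\frac{2}{\delta R}+2^{p-\delta R}.
\]
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:route} for each value of~$\omega$. The law of $(\xi_1,\dots,\xi_R)$ is the same for all values, so this sequence is independent of~$\omega$. Since $\E\xi\le\E\xi^2\le\delta/2$, Chebyshev's inequality gives $\Pr[\sum_t\xi_t>\delta R]\le2/(\delta R)$.

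Fix a sequence with sum at most $\delta R$, and take the barriers of Lemma~\ref{lem:barrier}. They do not depend on~$\omega$. Each is entirely closed with probability at least~$q$. These events are independent, because they concern disjoint sets of windows. If one of them occurs, the route is not winning, and the last claim of Lemma~\ref{lem:route} applies.
\end{proof}

\section{Round robin is optimal}\label{sec:rr}

\subsection{The Blocks}

Fix $p\ge2$, a channel $W$ and $\delta\in(0,\frac14]$. Let $K=\lceil6p^4/\delta^2\rceil$, which determines $k$ and~$m$. Put
\[
\Lambda=2^mpb,\qquad w=\lfloor(1-\delta)p\Lambda\rfloor .
\]
A \emph{cycle} with quota $r$ consists of $p$ levels with owners $1,\dots,p$, each with quota $r$ and length $\lceil(1+\delta)Cr\rceil$. The block of type $s\in[m]$ consists of $2^{m-s}$ cycles with quota $2^sb$, followed by one cycle with quota~$b$. Its word begins with the string
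\[
A_r=(1^r2^r\cdots p^r)^{\Lambda/(pr)},\qquad r=2^sb .
\]

Here $Z$ grows linearly in~$b$, so we can fix $b$ large enough that \eqref{eq:b} holds. Since $2^{-m}\le\delta/4$, we may also assume that every block has total length at most
\[
(1+\delta)C(\Lambda+pb)+p(2^m+1)\le(1+2\delta)C\Lambda .
\]
None of these parameters depends on~$N$. Given a large $N$, let $R$ be maximal with $n(1+2\delta)C\Lambda\le N$. Then $\pi_\sigma$ has length at most~$N$, and
\begin{equation}\label{eq:length}
Rw\ge(1-8\delta)\,pN/C
\end{equation}
when $b$ and $N$ are large.

\subsection{Analysis}

\begin{lemma}\label{lem:list}
A string $\tau\in[p]^w$ contains $A_{2^sb}$ as a subsequence for at most $K$ values of $s\in[m]$.
\end{lemma}
\begin{proof}
We work with real functions on $[w]\times[p]$ and the standard inner product. Let $f(t,i)$ be the indicator of $\tau_t=i$, so that $\|f\|^2=w\le p\Lambda$.

Suppose that $A_r$ is a subsequence of~$\tau$. Then a prefix of $[w]$ splits into $\Lambda/(pr)$ intervals~$J$, each of which splits into intervals $I_1,\dots,I_p$ such that $I_i$ contains at least $r$ occurrences of~$i$. For $t\in J$ define
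\[
g_r(t,i)=\frac{r}{|I_i|}\,\mathbf 1[t\in I_i]-\frac r{|J|},
\]
and let $g_r$ vanish after the prefix. Then $|g_r|\le1$. On each $J$, the function $g_r(\cdot,i)$ sums to zero for every~$i$, and $|g_r|$ sums to at most $2pr$ over $J\times[p]$.

The interval $J$ contributes at least $\sum_i r^2/|I_i|-r\ge p^2r^2/|J|-r$ to $\langle f,g_r\rangle$. Summing over $J$ and using the convexity of $1/x$ again, we get
\[
\langle f,g_r\rangle\ge\frac{\Lambda^2}{w}-\frac\Lambda p\ge\frac{\delta\Lambda}{p}.
\]

Now suppose that $A_{r'}$ is also a subsequence, with $r'\ge r$. As $t$ increases, $g_{r'}(t,\cdot)$ changes at most $\Lambda/r'$ times. An interval $J$ of $g_r$ within which it does not change contributes zero to $\langle g_r,g_{r'}\rangle$. Hence $|\langle g_r,g_{r'}\rangle|\le2p\Lambda r/r'$.

Let $g$ be the sum of the functions $g_r$ over all $r=2^sb$ for which $A_r$ is a subsequence, and let $L$ be their number. Summing the geometric series gives $\|g\|^2\le6p\Lambda L$. By the Cauchy--Schwarz inequality, $(L\delta\Lambda/p)^2\le\langle f,g\rangle^2\le6p^2\Lambda^2L$. So $L\le6p^4/\delta^2$.
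\end{proof}

We can now prove the lower bound of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:final}
Let $p\ge2$, let $\eta\in(0,1)$, and let $W$ be a noisy channel. For every large $N$ there is a binary $p$-party protocol of length $N$ with the following property. In any blackboard scheme over $W$ of length at most $(1-\eta)pN/C$, run on uniformly random inputs, each party outputs the transcript with probability $O_{p,\eta,W}(1/N)$.
\end{theorem}
\begin{proof}
Take $\delta=\eta/8$ and the protocol $\pi_\sigma$ above. By~\eqref{eq:length}, we may assume that the scheme has length~$Rw$. Cut its schedule into strings $\tau_1,\dots,\tau_R$ of length~$w$. Let $L_t$ be the set of types $s$ for which $A_{2^sb}$ is a subsequence of~$\tau_t$. By Lemma~\ref{lem:list}, $|L_t|\le K$.

Since $W$ is noisy, there are an output $y^*$, a number $\rho\in(0,1)$ and a channel $W'$ such that $W$ acts as follows. With probability $\rho$, independently of everything else, the transmission is \emph{blank} and the output is~$y^*$. Otherwise it passes through~$W'$.

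Let $\omega_t\in\{0,\dots,w\}$ be the number of consecutive blank transmissions at the start of~$\tau_t$. Given~$\omega_t$, their outputs are constants, so we delete these timesteps. The next transmission passes through~$W'$ and the remaining ones through~$W$. This is a window whose schedule is a suffix of~$\tau_t$, so the list $L_t$ is valid.

If $\omega_t=w$, all the cells of window $t$ are closed. Theorem~\ref{thm:general} therefore applies with $q=\rho^{wk}$. This number does not depend on~$N$, while $R$ grows linearly in~$N$.
\end{proof}

Because the success probability tends to zero, a variable stopping time does not help. A scheme with vanishing error and expected length at most $(1-2\eta)pN/C$ would stop within $(1-\eta)pN/C$ timesteps with probability at least~$\eta$, contradicting the theorem.

\subsection{A Constant Number of Erasures}

The next statement is the formal version of Theorem~\ref{thm:main2}. The channel is binary, and all parties see which transmissions were erased.

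\begin{theorem}\label{thm:final2}
For every $p\ge2$ and $\eta\in(0,1)$ there is $T_0$ such that, for every large~$N$, some binary $p$-party protocol of length $N$ has the following property. For every deterministic scheme of length at most $(1-\eta)pN$, there are inputs and a pattern of at most $T_0$ erasures on which no party outputs the transcript.
\end{theorem}
\begin{proof}
Use the same construction with $\delta=\eta/8$ and with $W$ the noiseless binary channel, so that $C=1$. Define the lists as before. Take one barrier from Lemma~\ref{lem:barrier} for $\xi_1=\dots=\xi_R=0$, and erase every window that it meets. This takes at most $T_0=kw$ erasures. After we delete the erased timesteps, the barrier is entirely closed.

Apply Lemma~\ref{lem:route}. With probability at least $(1-\delta/2)^R>0$, all the $\xi_t$ vanish, and then the route is not winning. So some final history of positive probability has a route that is not winning. Given that history, the probability that any party is correct is at most $p\,2^{p-\delta R}<1$.
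\end{proof}

In~\cite{GI} the parties may terminate at different times, and a terminated party is heard as silence. Theorem~\ref{thm:final2} covers this as well. Let a terminated party send zeros instead. The execution is unchanged until the first termination, so the first party to terminate is still correct. Hence, on some inputs and with at most $T_0$ erasures, nobody terminates within $(1-\eta)pN$ timesteps.

\section{A matching coding scheme}\label{sec:scheme}

In this section $W$ has binary input, and we work in the blackboard model with shared randomness. Let $\alpha$ be the probability of the input~$1$ under a capacity-achieving distribution. Since $C>0$, we have $0<\alpha<1$, so \eqref{eq:kkt} is an equality for both inputs. We do not consider computational efficiency.

\subsection{The Coding Scheme}

Any protocol of length $N$ is pointer chasing on the binary tree of depth~$N$: the label of a node is the bit that its owner would send there. Using shared randomness, the parties swap the two children of every node independently with probability~$\frac12$. This preserves the owners and makes the labels independent and uniform. The swaps are used again only to translate the output back. So we may assume that the labels are uniformly random.

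The parties perform $G=\lceil(N+N^{2/3})/C\rceil$ \emph{sweeps} of $p$ transmissions each. In the description of a sweep, all probabilities are conditioned on the channel outputs of the earlier sweeps.
\begin{enumerate}
\item Everyone computes a \emph{guess}, which is a root-to-leaf path. At each node, the guess follows the label that is more likely given that the true path reaches this node. Ties are broken in favor of~$0$.
\item Each party $P$ finds the first of its own nodes on the guess whose label leaves the guess. Call this node $J_P$, and put $J_P=\infty$ if there is none.
\item Each party $P$ sends a bit $X_P$ with $\Pr[X_P=1]=\alpha$. If $J_P\ne\infty$, this bit is a public function of~$J_P$. If $J_P=\infty$, it is a private coin with a public bias.
\end{enumerate}

After the sweeps, the parties search for the true path among the guesses. While at least two distinct guesses remain, they choose a node that lies on between a third and two thirds of them. Each party announces whether all of its labels above that node lead toward it. The true path passes through the node exactly when all answers are positive, and the parties discard the guesses that disagree with the outcome. They output the last remaining guess. There are $O(\log N)$ queries, and every answer is repeated $O(\log N)$ times, so that all answers are decoded correctly with probability $1-o(1)$.

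\subsection{Analysis}

As before, the labels of different parties are independent given the channel outputs.

\begin{lemma}\label{lem:split}
Step 3 can always be carried out.
\end{lemma}
\begin{proof}
Let $a_i$ be the probability that $J_P$ is the $i$-th of $P$'s $s$ nodes on the guess, and let $a_\infty=\Pr[J_P=\infty]$. Consider the probability that the label of the $i$-th node leaves the guess, given that $P$'s earlier labels on the guess do not. By independence, it is unchanged if we condition instead on the true path reaching that node. So it is at most~$\frac12$. Hence $a_\infty>0$ and
\[
a_i\le a_{i+1}+\dots+a_s+a_\infty .
\]

Start with the residue $\beta=\alpha$ and go through $i=1,\dots,s$. If $\beta\ge a_i$, assign the bit~$1$ to the $i$-th node and subtract $a_i$ from~$\beta$. Otherwise assign it the bit~$0$. By induction and the displayed inequality, $0\le\beta\le a_{i+1}+\dots+a_s+a_\infty$ after step~$i$. Finally, give the coin the bias $\beta/a_\infty$.
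\end{proof}

The following theorem completes the proof of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:final3}
Fix $p\ge2$ and a binary-input channel~$W$. Every binary $p$-party protocol of length $N$ has a blackboard scheme over~$W$ of length $pN/C+O(N^{2/3})$ in which, for every input, all parties output the transcript with probability $1-o(1)$.
\end{theorem}
\begin{proof}
The length is clear. It remains to show that, with probability $1-o(1)$, some guess is the true path.

Condition on the true path~$v$, and follow the logarithm of its posterior probability given the channel outputs. This starts at $-N$ and never exceeds~$0$. Given the earlier outputs alone, the bits $X_P$ of a sweep are independent with bias~$\alpha$, so its outputs $y$ have law~$Q^{\otimes p}$. Let $Q_v$ be their law given the earlier outputs and~$v$. By Bayes' rule, the sweep adds the increment $\log(Q_v(y)/Q^{\otimes p}(y))$, whose conditional mean is $\KL(Q_v\|Q^{\otimes p})$.

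Suppose that the guess is not~$v$, and let $P$ own the node at which they separate. This node is~$J_P$, so $v$ determines~$X_P$. Keeping only $P$'s coordinate, we get
\[
\KL(Q_v\|Q^{\otimes p})\ge\KL(W(\cdot|X_P)\,\|\,Q)=C .
\]
The increment is at most a constant, and it is below $-x$ with probability at most~$2^{-x}$. So its conditional variance is $O(1)$.

If no guess equals~$v$, the conditional means sum to at least $N+N^{2/3}$, while the increments sum to at most~$N$. By Chebyshev's inequality for martingales, this has probability $O(G/N^{4/3})=o(1)$.
\end{proof}

\section{A lower bound in the noisy broadcast setting}\label{sec:bc}

For a fixed number $p$ of parties, Theorem~\ref{thm:final} already gives overhead $p-o(1)$ in the noisy broadcast model. Indeed, the channel that outputs all the received copies is noisy and has capacity at most~$1$. To get a strong bound in terms of~$N$, we use much shorter blocks, and we close a cell by erasing only what one party hears.

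\begin{theorem}\label{thm:final4}
Consider the binary noisy broadcast model, or its erasure version, with a fixed noise probability~$\eps$. There is $c=c(\eps)>0$ such that the following holds for every large $N$ and any number of parties that is at least $\log^4N$. There is a binary protocol of length $N$ for which every scheme of length at most
\[
cN\sqrt{\log N/\log\log N}
\]
succeeds with probability $o(1)$ on uniformly random inputs.
\end{theorem}
\begin{proof}
A receiver can turn erasures of probability $2\eps$ into flips of probability $\eps$ by replacing each erasure with a random bit. So it suffices to treat the erasure version.

Let $\kappa=\lfloor c'\sqrt{\log N/\log\log N}\rfloor$ for a small constant $c'=c'(\eps)>0$. We apply Section~\ref{sec:general} with $W$ the noiseless binary channel and with
\[
\delta=\tfrac14,\qquad K=16\kappa,\qquad b=\lceil c_1\log\kappa\rceil,\qquad w=Kb,\qquad R=\lfloor N/(16b)\rfloor .
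\]
Then $k=12K$, $n=2R$ and $m=O(\kappa^7)$. The labels are held by parties $0,1,\dots,m$, so $p=m+1\le\log^4N$. The remaining parties have no input. The block of type $s$ has four levels with owners $0,s,0,s$, each with quota $b$ and length~$2b$. Its word is $0^bs^b0^b$.

We have $Z=O(\kappa^7+\kappa b)$, so \eqref{eq:b} holds if the absolute constant $c_1$ is large enough. The protocol $\pi_\sigma$ has length $16bR\le N$. Since $Rw\ge\kappa N/2$, it is enough to rule out schemes of length~$Rw$.

Cut such a scheme into $R$ intervals of $w$ timesteps, and let $\omega_t$ be the pattern of all erasures in interval~$t$. Given~$\omega$, every bit sent is a function of the speaker's input and of the bits sent earlier. So each interval is a window over the noiseless channel.

Call a party $s\in[m]$ \emph{deaf} in window~$t$ if all the copies it receives in that window are erased. The bits that a deaf party sends in the window do not depend on the other parties' bits in the window. We may therefore move the timesteps of all deaf parties to the front of the window, without changing any bit sent. We take this reordered schedule, which depends only on~$\omega_t$, as the schedule of window~$t$.

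If $s$ is deaf, all its timesteps now precede those of party~$0$. So every cell of type $s$ in that window is closed. Consequently, any $k$ cells are all closed with probability at least $q=\eps^{wk}$. Let $L_t$ be the set of parties in $[m]$ that speak at least $b$ times in window~$t$. This list is valid for every~$\omega$ and has size at most $w/b=K$.

Theorem~\ref{thm:general} now applies. We have $wk=O(\kappa^2\log\kappa)$, so $q\ge N^{-1/2}$ if $c'$ is small enough. The numbers $K$, $k$, $b$ and $p$ are polylogarithmic in~$N$. Hence $q\lfloor\delta R/(Kk)\rfloor$ and $\delta R-p$ both tend to infinity, and all three terms in the bound tend to zero.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BBCR13} B.~Barak, M.~Braverman, X.~Chen, and A.~Rao. How to compress interactive communication. \emph{SIAM J. Comput.}, 2013.

\bibitem{BKOS} A.~Ben-Yishai, Y.-H.~Kim, O.~Ordentlich, and O.~Shayevitz. A lower bound on the essential interactive capacity of binary memoryless symmetric channels. arXiv:1908.07367.

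\bibitem{BEGH18} M.~Braverman, K.~Efremenko, R.~Gelles, and B.~Haeupler. Constant-rate coding for multiparty interactive communication is impossible. \emph{J. ACM}, 2018.

\bibitem{BM14} B.~Bukh and J.~Ma. Longest common subsequences in sets of words. \emph{SIAM J. Discrete Math.}, 2014.

\bibitem{CS20} G.~Cohen and S.~Samocha. Palette-alternating tree codes. ECCC TR20-014, 2020.

\bibitem{DHMSY18} V.~Dani, T.~P.~Hayes, M.~Movahedi, J.~Saia, and M.~Young. Interactive communication with unknown noise rate. \emph{Inform. and Comput.}, 2018.

\bibitem{EKPS21} K.~Efremenko, G.~Kol, D.~Paramonov, and R.~R.~Saxena. Tight bounds for general computation in noisy broadcast networks. \emph{FOCS}, 2021.

\bibitem{EKPS23} K.~Efremenko, G.~Kol, D.~Paramonov, and R.~R.~Saxena. The rate of interactive codes is bounded away from~1. \emph{STOC}, 2023. ECCC TR24-112.

\bibitem{EKS18} K.~Efremenko, G.~Kol, and R.~R.~Saxena. Interactive coding over the noisy broadcast channel. \emph{STOC}, 2018.

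\bibitem{FGG24} E.~Fargion, R.~Gelles, and M.~Gupta. Interactive coding with unbounded noise. arXiv:2407.09463.

\bibitem{Gal68} R.~G.~Gallager. \emph{Information Theory and Reliable Communication}. Wiley, 1968.

\bibitem{Gal88} R.~G.~Gallager. Finding parity in a simple broadcast network. \emph{IEEE Trans. Inform. Theory}, 1988.

\bibitem{Gel17} R.~Gelles. Coding for interactive communication: A survey. \emph{Found. Trends Theor. Comput. Sci.}, 2017.

\bibitem{GH17} R.~Gelles and B.~Haeupler. Capacity of interactive communication over erasure channels and channels with feedback. \emph{SIAM J. Comput.}, 2017.

\bibitem{GI} R.~Gelles and S.~V.~Iyer. Interactive coding resilient to an unknown number of erasures. arXiv:1811.02527.

\bibitem{GPW17} M.~G\"o\"os, T.~Pitassi, and T.~Watson. Query-to-communication lifting for BPP. \emph{FOCS}, 2017.

\bibitem{GKS08} N.~Goyal, G.~Kindler, and M.~Saks. Lower bounds for the noisy broadcast problem. \emph{SIAM J. Comput.}, 2008.

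\bibitem{GHS20} V.~Guruswami, B.~Haeupler, and A.~Shahrasbi. Optimally resilient codes for list-decoding from insertions and deletions. \emph{STOC}, 2020. arXiv:1909.10683.

\bibitem{Hae14} B.~Haeupler. Interactive channel capacity revisited. \emph{FOCS}, 2014.

\bibitem{HS17} B.~Haeupler and A.~Shahrasbi. Synchronization strings: Codes for insertions and deletions approaching the Singleton bound. \emph{STOC}, 2017.

\bibitem{HV17} B.~Haeupler and A.~Velingker. Bridging the capacity gap between interactive and one-way communication. \emph{SODA}, 2017. arXiv:1605.08792.

\bibitem{Hor63} M.~Horstein. Sequential transmission using noiseless feedback. \emph{IEEE Trans. Inform. Theory}, 1963.

\bibitem{KR13} G.~Kol and R.~Raz. Interactive channel capacity. \emph{STOC}, 2013.

\bibitem{Sch92} L.~J.~Schulman. Communication on noisy channels: A coding theorem for computation. \emph{FOCS}, 1992.

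\bibitem{Sch96} L.~J.~Schulman. Coding for interactive communication. \emph{IEEE Trans. Inform. Theory}, 1996.

\bibitem{SF11} O.~Shayevitz and M.~Feder. Optimal feedback communication via posterior matching. \emph{IEEE Trans. Inform. Theory}, 2011.

\end{thebibliography}

\end{document}
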